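\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\U}{\mathbb U}
\newcommand{\Ub}{\overline{\mathbb U}}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathcal G}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\cp}{cap}

\title[Conformal restriction for thick loops]{Werner measure and the classification of conformal restriction measures on thick loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all conformally invariant restriction measures on continua that go around a ring domain, assuming only that holes are filled and that ring domains of finite modulus have finite mass. Each is a unique mixture of extreme measures. These are Werner measure on simple loops, a family of measures on pinched rings with exponents in $(5/8,35/24]$, and a family of measures on closed rings of prescribed modulus. We compute the mass of a ring domain for all of them. In particular, Werner measure is the only one, up to a constant, that is carried by sets with empty interior. As an application we find the mass of the Brownian loops that wind once around an annulus and whose inner and outer boundaries touch.
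\end{abstract}

\maketitle

\section{Introduction}

Werner \cite{W} showed that, up to a constant factor, exactly one nondegenerate measure on simple loops in Riemann surfaces is compatible with conformal maps and with passing to subsurfaces. Bauer \cite{B} built this measure from chordal $\text{SLE}_{8/3}$ and proved its uniqueness by an elementary argument. The existence and uniqueness theorem of these papers assumes that the random set is a simple loop. Here we remove that assumption and find all the measures that result.

A measure on loops in a Riemann surface is pieced together from its restrictions to ring domains \cite[Proposition 2]{B}, so we work with ring domains throughout. A {\em thick loop} in a ring domain $U$ is a compact connected set $K\subset U$ such that $U\setminus K$ has two components, one at each end of $U$. Any continuum that separates the two ends becomes a thick loop when its holes are filled. A {\em restriction family} assigns to each ring domain $U$ of finite modulus a finite measure $\mu^U$ on its thick loops, subject to two conditions:
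\begin{itemize}
\item {\em (Conformal invariance)} A conformal map of $U$ onto $V$ carries $\mu^U$ to $\mu^V$.
\item {\em (Restriction)} If $V\subset U$ separates the ends of $U$, then $\mu^V$ and $\mu^U$ agree on the thick loops of $V$.
\end{itemize}
The total mass of $\mu^U$ is then a function $F(a)$ of the modulus $a$ of $U$, which we call the {\em mass function}. The nondegeneracy condition of \cite{W,B} implies $F(a)=O(a)$. We put no bound on the growth of $F$.

Our main result, Theorem \ref{T:main}, says that the restriction families are exactly the mixtures
\[
\mu=\int_{[1,3]}\mu_x\,\sigma(dx)+\int_{(0,\infty)}\mu^{s}\,\rho(ds),
\]
where $\sigma$ and $\rho$ are measures that are finite on bounded sets, and that $\mu$ determines $\sigma$ and $\rho$. Here $\mu_1$ is Werner measure. Under $\mu_x$, $1<x\le3$, the set $K$ is the region between two distinct simple loops that touch. Under $\mu^s$ it is a closed ring of modulus $s$. The mass function of $\mu_x$ decays like $\exp(-(2\pi^2\alpha+o(1))/a)$ as $a\searrow0$, where
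\begin{equation}\label{E:alpha}
\alpha=\frac{(x+3)^2-1}{24}\in\Big[\frac58,\frac{35}{24}\Big].
\end{equation}

In Section \ref{S:P} we fix notation and quote the one exact formula for Werner measure on which the proof depends. In Section \ref{S:O} we study a one-sided version of the problem, for hulls that contain the unit disk. Composition of such measures corresponds to convolution on the half-line.

The central step is in Section \ref{S:U}. We apply a differential operator of infinite order to the function that describes a one-sided measure. We show that the result is a positive measure on $(0,\infty)$, and that it determines the distribution of those hulls whose boundary avoids the unit circle. No regularity is known beforehand, and we obtain it by averaging over dilations.

In Section \ref{S:T} we treat the hulls whose boundary touches the circle. After composition with a suitable semigroup, the positive measures of Section \ref{S:U} form a nonnegative solution of the heat equation in a quadrant. Widder's theorem represents it by data on the two sides of the quadrant, and these data give $\sigma$ and $\rho$. We pass to thick loops in Section \ref{S:L}. Section \ref{S:M} contains explicit mass functions and the application to Brownian loops.

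\subsection{Motivation and earlier work}
For sets joining two boundary points, Lawler, Schramm and Werner \cite{LSW} classified all restriction measures. There is one for each exponent $\alpha\ge5/8$, and $\text{SLE}_{8/3}$ is the case $\alpha=5/8$. Wu \cite{Wu} and Qian \cite{Q} did the same in the radial and trichordal cases. In these settings there are marked points, and the probabilities are powers of derivatives at those points. For loops the unknown is a whole function of the modulus, and the answer has a different form. The exponents of extreme measures stop at $35/24$, the value at which chordal restriction samples lose their cut points \cite{W3}. Beyond that value the parameter is a modulus.

Later work on Werner's theorem has mostly kept the loops simple and varied the central charge, as proposed by Kontsevich and Suhov \cite{KS}. See \cite{Z1} for existence and \cite{BJ,CG} for uniqueness. The mass function of Werner measure was bounded in \cite{B}. Its exact form, predicted by Cardy \cite{C}, was proved by Ang, Remy and Sun \cite{ARS}. Their method also gives Proposition \ref{P:input} below \cite{CFSX,CX}, so the case $x=1$ of our formulas is not a new proof of Cardy's formula. Werner measure weighted by a function of a modulus appears in \cite{CFSX,CX}.

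We borrow two further ideas. Composing restriction measures, with $\sqrt{24\alpha+1}-1$ as additive parameter, goes back to Lawler and Werner \cite{LW1}. The construction of one-sided restriction samples from Poisson clouds of Brownian excursions is in \cite{W2}.

\section{Preliminaries}\label{S:P}

We write $\U$ for the open unit disk, and give $\{R_1<|z|<R_2\}$ the modulus $\log(R_2/R_1)$. The modulus is continuous along increasing sequences of ring domains. A {\em domain} $D$ will always be bounded, simply connected, and contain $0$. A {\em hull} $H$ is a compact connected subset of $\C$ with connected complement and with $0$ in its interior. Let $\Phi_H$ be the conformal map of $\C\setminus\Ub$ onto $\C\setminus H$ with $\Phi_H(z)\sim\cp(H)z$ at infinity, $\cp(H)>0$. By Koebe's theorem, $H\subset4\cp(H)\Ub$. For a domain or a hull $A$, put
\[
r(A)=\log\operatorname{dist}(0,\partial A).
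\]

If $K$ is a thick loop in $\C\setminus\{0\}$, let $K^-$ be the bounded component of $\C\setminus K$ and let $K^+=K\cup K^-$. Then $K^-$ is a domain and $K^+$ is a hull. For a hull $B\subset D$ we have $K\subset D\setminus B$ if and only if $B\subset K^-$ and $K^+\subset D$. Hulls and thick loops carry the Borel $\sigma$-algebra of the Hausdorff metric.

\begin{lemma}\label{L:pi}
A finite signed measure on hulls is determined by its values on the events $\{H\subset D\}$. So is a positive measure that is finite on these events. The same holds for thick loops and the events $\{K\subset D\setminus B\}$.
\end{lemma}

\begin{proof}
Each family of events, with the empty event added, is stable under intersection. Indeed, $D,D'$ may be replaced by the component of $0$ in $D\cap D'$, and $B,B'$ by $B\cup B'$ with its holes filled. The events are open, and the countably many given by rational polygons separate points. Both spaces are Borel subsets of the Polish space of nonempty compact sets, so these events generate the Borel $\sigma$-algebra. Now apply Dynkin's lemma and exhaust the space.
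\end{proof}

It follows that a restriction family is the same thing as a measure $\mu$ on thick loops in $\C\setminus\{0\}$ with
\begin{equation}\label{E:two}
\mu(K\subset D\setminus B)=F(\md(D\setminus B))<\infty\qquad\text{for all }B\subset D,
\end{equation}
and that $F$ determines $\mu$.

Next we collect some special functions. Functions of $a>0$ are extended by zero to $a\le0$. We write $*$ for convolution and $\hat f(\lambda)$ for the Laplace transform, and put $u=\pi\sqrt{\lambda/3}$. By Titchmarsh's theorem, a nonzero factor may be cancelled from an identity between convolutions of locally finite measures on $[0,\infty)$. For $x\in\mathbb R$ and $\tau>0$ let
\[
g_x(a)=\sqrt{\frac\pi a}\,e^{-\pi^2x^2/(12a)},\qquad p_\tau(a)=\frac{\tau\,g_\tau(a)}{\sqrt{12}\,a}.
\]
Then $\hat g_x=\pi\lambda^{-1/2}e^{-|x|u}$ and $\hat p_\tau=e^{-\tau u}$. Both $g_\tau(a)$ and $p_\tau(a)$ solve
\begin{equation}\label{E:heat}
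\partial_a v=\frac3{\pi^2}\,\partial_\tau^2v.
\end{equation}
For $x\in[0,3]$ put $c_x=\frac2{\sqrt3}\cos\frac{\pi x}6$ and
\begin{equation}\label{E:theta}
\theta_x(a)=\sum_{n=0}^\infty\frac{\cos((2n+1)\pi x/6)}{\cos(\pi x/6)}\,e^{-(2n+1)^2a/12},
\end{equation}
with the value at $x=3$ defined by continuity. By identities of Euler and Jacobi, two of these functions are products:
\[
\eta(a):=\theta_1(a)=e^{-a/12}\prod_{n\ge1}(1-e^{-2na}),\qquad k(a):=\theta_3(a)=\eta(a/3)^3.
\]
For $x<3$, $c_x\theta_x$ is a positive multiple of the Dirichlet heat kernel of $(-3,3)$ from $0$ to $x$. So every $\theta_x$ is positive on $(0,\infty)$, and the method of images gives
\begin{equation}\label{E:images}
c_x\theta_x=\sum_{j\in\mathbb Z}(-1)^jg_{x+6j},\qquad
c_x\hat\theta_x=\frac\pi{\sqrt\lambda}\,\frac{\sinh(3-x)u}{\cosh3u}.
\end{equation}
Letting $x\nearrow3$ we get $\hat k=3\pi/\cosh3u$. As $a\to\infty$, $\theta_x/\eta\to1$ uniformly in $x$. As $a\searrow0$,
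\begin{equation}\label{E:small}
\theta_x/\eta\to\infty\ \text{ if }x<1,\qquad\theta_x/\eta\to0\ \text{ if }x>1.
\end{equation}
Comparing Laplace transforms, we find for $x\ge0$ and $\tau>0$
\begin{align}
g_x&=1_{\{x<3\}}\,c_x\theta_x+\frac1{6\pi}\,k*(g_{x-3}+g_{x+3}),\label{E:split}\\
p_\tau*\eta&=1_{\{\tau<2\}}\,c_{1+\tau}\theta_{1+\tau}+\frac1{6\pi}\,k*(g_{\tau-2}-g_{\tau+2}).\label{E:split2}
\end{align}

Let $W$ be Werner measure on the simple loops $\ell\subset\C$ that surround $0$. It satisfies \eqref{E:two}, see \cite{W,B}. We often identify $\ell$ with the hull $\ell^+$. Scale invariance gives
\[
W=\int_{\mathbb R}\int\delta_{e^r\ell}\,W^\#(d\ell)\,dr
\]
for a measure $W^\#$ on loops with $r(\ell)=0$. By nondegeneracy and invariance under $z\mapsto1/z$, the measure $W^\#$ is finite. Let $W_+$ be the restriction of $W$ to $\{r>0\}$, and for a loop in this set put $s(\ell)=\md(\ell^-\setminus\Ub)$.

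\begin{proposition}[{\cite[Section 2]{CX}; see also \cite{ARS,CFSX}}]\label{P:input}
The constant factor in $W$ can be chosen so that, for $\lambda>0$ and bounded positive continuous $f$,
\[
\int\cp(\ell)^{-\lambda-1/12}f(s(\ell))\,W_+(d\ell)=\frac{3\sqrt\lambda}{\sinh2u}\int_0^\infty e^{-\lambda s}\eta(s)f(s)\,ds.
\]
\end{proposition}

The statement in \cite{CX} concerns the conformal radius of loops in $\U$. We have applied $z\mapsto1/z$, written $s$ for their $2\pi\tau$, and shifted $\lambda$ by $1/12$. We use this normalization of $W$ from now on.

By the product formula for $\sinh$, the function $3\sqrt\lambda/\sinh2u$ is the Laplace transform of a finite measure $w$ on $[0,\infty)$. By \eqref{E:images}, $w*\eta=k$. For a measure $\nu$ on hulls containing $\Ub$, let $\nu^\circ$ be the image of $\cp(H)^{-1/12}\nu(dH)$ under $H\mapsto\log\cp(H)$. Proposition \ref{P:input} and a monotone class argument give
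\begin{equation}\label{E:input}
\big(f(s(\ell))\,W_+\big)^\circ=w*(\eta f)\qquad\text{for all measurable }f\ge0.
\end{equation}

\section{One-sided restriction measures}\label{S:O}

A measure $\nu$ on hulls containing $\Ub$ is {\em one-sided with function $G$} if
\begin{equation}\label{E:one}
\nu(H\subset D)=G(\md(D\setminus\Ub))<\infty\qquad\text{for all }D\supset\Ub.
\end{equation}
We then call $G$ {\em admissible}. It is nondecreasing and it determines $\nu$. By Koebe's theorem, $\nu^\circ$ is finite on bounded sets. For example, $f(s(\ell))W_+$ is one-sided for every bounded $f\ge0$, by the conformal invariance of $W$.

For hulls $H,H'\supset\Ub$ let $H\circ H'=H\cup\Phi_H(H'\setminus\Ub)$. This is a hull of capacity $\cp(H)\cp(H')$. The image $\nu\circ\nu'$ of $\nu\otimes\nu'$ under this operation therefore satisfies $(\nu\circ\nu')^\circ=\nu^\circ*\nu'^\circ$.

\begin{lemma}\label{L:conv}
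Let $\nu,\nu'$ be one-sided with functions $G,G'$. Then $\eta G=\eta*\nu^\circ$, and in particular $G$ is continuous. The measure $\nu\circ\nu'$ is one-sided with function $(\nu^\circ*(\eta G'))/\eta$.
\end{lemma}

\begin{proof}
Restrict $\nu\otimes W$ to the pairs with $H\subset\ell^-$ and take the marginal of $\ell$. Integrating first over $H$ we get $G(s(\ell))W_+$. Integrating first over $\ell$ we get $\nu\circ W_+$, because $\Phi_H$ carries $W_+$ to the restriction of $W$ to loops surrounding $H$. So $w*(\eta G)=\nu^\circ*w*\eta$ by \eqref{E:input}. Cancelling $w$ gives $\eta G=\eta*\nu^\circ$ almost everywhere. Since $G$ is monotone and $\eta*\nu^\circ$ is continuous, this holds everywhere.

Next, applying \eqref{E:one} to $\nu'$ and the ring domain $\Phi_H^{-1}(D\setminus H)$,
\[
(\nu\circ\nu')(\text{hulls in }D)=\int_{H\subset D}G'(\md(D\setminus H))\,\nu(dH)<\infty.
\]
By Lemma \ref{L:pi}, a conformal map of $D\setminus\Ub$ onto $D_1\setminus\Ub$ that preserves the inner end carries $\nu$ on $\{H\subset D\}$ to $\nu$ on $\{H\subset D_1\}$. So the integral depends only on $\md(D\setminus\Ub)$, and the first part identifies it.
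\end{proof}

\begin{lemma}\label{L:limit}
Let $\nu_n$ be finite one-sided measures that converge weakly, as measures on continua, to $\nu$. Suppose that their functions converge pointwise to a continuous $G$. Then $\nu$, after holes are filled, is one-sided with function $G$.
\end{lemma}

\begin{proof}
Take domains $D_j\nearrow D$ with $\Ub\subset D_j$ and $\overline{D_j}\subset D$. The portmanteau theorem gives
\[
\nu(H\subset D_j)\le G(\md(D_j\setminus\Ub))\le\nu(H\subset\overline{D_j})\le\nu(H\subset D).
\]
Let $j\to\infty$. Filling holes does not affect the event $\{H\subset D\}$.
\end{proof}

We want to condition $W_+$ on the value of $s(\ell)$, and to differentiate the result infinitely often. For a domain $D$ and $h>0$ let
\[
s_D(h)=\md\big(D\setminus e^{r(D)-h}\Ub\big).
\]
This function does not change when $D$ is dilated.

\begin{lemma}\label{L:analytic}
The function $s_D$ is an analytic bijection of $(0,\infty)$ with $s_D'\ge1$. For each compact $J\subset(0,\infty)$ there is a constant $C$, independent of $D$, such that the inverse function $h_D$ satisfies $|h_D^{(n)}|\le C^{n+1}n!$ on $J$ for all $n\ge0$.
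\end{lemma}

\begin{proof}
We may assume that $\U\subset D$ and $1\in\partial D$. Write $s=s_D$ and $z=e^{\xi+i\vartheta}$. Clearly $s(h)\ge h$.

We first continue $s$ analytically. The Dirichlet energy of the condenser $D\setminus e^{-h}\Ub$ is $2\pi/s(h)$. Substitute $\xi/h$ for $\xi$ in the layer $-h<\xi<0$. This shows that $2\pi/s(h)$ is the minimum of $Q_h(v,v)$ over $v\in v_0+H^1_0(D\setminus e^{-1}\Ub)$. Here $v_0\in C_c^\infty(\U)$ is real and equals $1$ on $e^{-1}\Ub$, and
\[
Q_h(v,\tilde v)=\int_{D\setminus\U}\nabla v\cdot\overline{\nabla\tilde v}+\int_0^{2\pi}\!\!\int_{-1}^0\Big(\frac1h\,v_\xi\overline{\tilde v_\xi}+h\,v_\vartheta\overline{\tilde v_\vartheta}\Big)d\xi\,d\vartheta.
\]
For complex $h$ with $\Re h>0$ this form is coercive and depends holomorphically on $h$. By the Lax--Milgram theorem there is a unique $v_h\in v_0+H_0^1$ with $Q_h(v_h,\cdot)=0$ on $H^1_0$, and $v_h$ is holomorphic in $h$. Hence $Q_h(v_h,v_0)=Q_h(v_h,v_h)$ is holomorphic and has positive real part. So $s$ extends to a holomorphic self-map of the right half-plane. By the Schwarz--Pick lemma,
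\begin{equation}\label{E:pick}
|s(h\zeta)|\le2s(h)\qquad\text{for }h>0,\ |\zeta-1|\le1/2.
\end{equation}

Next we bound $s'$ from below. Let $\omega$ be the harmonic measure of $\partial D$ in $D\setminus e^{-h}\Ub$. With integrals taken over the circle $\xi=-h$,
\[
\int\omega_\xi\,d\vartheta=\frac{2\pi}s,\qquad s'=\frac{s^2}{2\pi}\int\omega_\xi^2\,d\vartheta,
\]
the second identity being Hadamard's variational formula. The Cauchy--Schwarz inequality gives $s'\ge1$.

Now let $h\le1$, and let $c$ denote positive absolute constants. Start a Brownian motion in the $(\xi,\vartheta)$-plane at $(-h/2,\vartheta)$, where $|\vartheta|\le h$. With probability at least $c$ it makes a loop around $(0,0)$, within distance $h/4$ of that point, before it reaches $\xi=-h$. Such a loop meets the connected set $\partial D$. Thus $\omega\ge c$ at these starting points. The maximum principle in the rectangle $(-h,-h/2)\times(-h,h)$ then gives $\omega_\xi(-h,\vartheta)\ge c/h$ for $|\vartheta|\le h/2$. Hence $s'\ge cs^2/h$ for $h\le1$. Integrating this inequality shows that $s(0+)=0$, so $s$ is a bijection. Together the two bounds give
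\[
hs'(h)/s(h)\ge c\min(s(h),1/s(h))\qquad\text{for all }h>0.
\]

Suppose $s(h)\in J$. The map $\zeta\mapsto s(h\zeta)/s(h)$ is bounded by \eqref{E:pick}, and its derivative at $1$ is bounded below in terms of $J$. So it has an inverse, with values in $|\zeta-1|<1/2$, on a disk about $1$ whose radius depends only on $J$. Thus $h_D$ is holomorphic and bounded by $\frac32\max J$ on a disk of fixed radius about each point of $J$. Cauchy's estimates finish the proof.
\end{proof}

Write $h_\ell$ for $h_{\ell^-}$, and for $s>0$ define the finite measure
\begin{equation}\label{E:nus}
\nu^s=\frac1{\eta(s)}\int h_\ell'(s)\,\delta_{e^{h_\ell(s)}\ell}\,W^\#(d\ell).
\end{equation}
It is carried by simple loops with $s(\ell)=s$, and it is weakly continuous in $s$. The substitution $r=h_\ell(s)$ gives
\begin{equation}\label{E:disint}
f(s(\ell))\,W_+=\int_0^\infty\nu^s\,\eta(s)f(s)\,ds.
\end{equation}

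\begin{lemma}\label{L:nus}
The measure $\nu^s$ is one-sided with function $k(a-s)/\eta(a)$.
\end{lemma}

\begin{proof}
By \eqref{E:input} and Lemma \ref{L:conv}, for bounded $f$ the measure \eqref{E:disint} has the function $(k*(\eta f))/\eta$. Take $\eta f=n1_{[s,s+1/n]}$ and apply Lemma \ref{L:limit}.
\end{proof}

\section{Uniqueness away from the circle}\label{S:U}

Let $\G$ be the Gevrey class of smooth compactly supported functions $\psi$ on $\mathbb R$ such that, for some $C$,
\begin{equation}\label{E:gevrey}
|\psi^{(n)}|\le C^{n+1}(n!)^{3/2}\qquad\text{for all }n\ge0.
\end{equation}
Let $\G_+$ consist of those with support in $(0,\infty)$. We use two standard facts \cite[Sections 1.3 and 8.4]{H}. First, $\G$ contains nonnegative bump functions, so it is dense in $C_c^\infty$. Second, bounds of the form \eqref{E:gevrey} are preserved by products and by composition with analytic functions, and the new constant depends only on the constants of the data.

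Wherever \eqref{E:gevrey} holds, the series
\[
\Lambda\psi=\frac1{3\pi}\sum_{n=0}^\infty\frac{(-3\pi^2)^n}{(2n)!}\,\psi^{(n)}
\]
is dominated by a convergent series that depends only on $C$. Since $\Lambda$ multiplies $e^{-\lambda a}$ by $\cosh(3u)/(3\pi)=1/\hat k(\lambda)$, taking Fourier transforms gives
\begin{equation}\label{E:inverse}
\int_0^\infty k(t)\,\Lambda\psi(s+t)\,dt=\psi(s),\qquad\psi\in\G.
\end{equation}
Also, $\cosh3u$ vanishes at $\lambda=-(2n+1)^2/12$. Integration by parts in \eqref{E:theta} therefore shows that $\int\theta_x\Lambda\psi=0$ for $\psi\in\G_+$. So if $\rho_0$ is a function on $(0,\infty)$ that is integrable on bounded sets, and $c$ is a constant, then
\begin{equation}\label{E:read}
\int(c\,\theta_x+k*\rho_0)\,\Lambda\psi\,da=\int\rho_0\,\psi\,da,\qquad\psi\in\G_+.
\end{equation}

\begin{theorem}\label{T:local}
Let $\nu$ be one-sided with function $G$. There is a positive measure $\rho$ on $(0,\infty)$, finite on bounded sets, such that
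\begin{equation}\label{E:L}
L(\psi):=\int_0^\infty\eta G\,\Lambda\psi\,da=\int\psi\,d\rho\qquad\text{for all }\psi\in\G_+.
\end{equation}
The restriction of $\nu$ to $\{r>0\}$ equals $\int\nu^s\rho(ds)$.
\end{theorem}

\begin{proof}
{\em Step 1: averaging over dilations.} Let $\varphi\in\G$ be nonnegative with support in $[-\epsilon,\epsilon]$. Let $\nu_\varphi$ be the image of $\varphi(y)\,dy\otimes\nu$ under $(y,H)\mapsto e^yH$. For a domain $D$ put
\[
\psi_D(s)=\varphi\big(r(D)-h_D(s)\big)\,h_D'(s)/\eta(s),\qquad s>0,
\]
and write $\psi_\ell$ for $\psi_{\ell^-}$. By \eqref{E:nus},
\begin{equation}\label{E:smooth}
(\nu^s)_\varphi=\psi_\ell(s)\,W(d\ell).
\end{equation}
Suppose that $r(D)>2\epsilon$. Then $\psi_D$ belongs to $\G_+$ and has support in $(\epsilon,\infty)$. The substitution $y=r(D)-h_D(a)$ gives
\begin{equation}\label{E:avoid}
\nu_\varphi(H\subset D)=\int\varphi(y)\,G(\md(D\setminus e^y\Ub))\,dy=\int_\epsilon^\infty\eta G\,\psi_D\,da.
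\end{equation}
Apply this to $\nu^s$. By \eqref{E:smooth} and Lemma \ref{L:nus},
\begin{equation}\label{E:key}
\int_{\ell\subset D}\psi_\ell(s)\,W(d\ell)=\int_0^\infty k(t)\,\psi_D(s+t)\,dt.
\end{equation}

{\em Step 2: a density for $\nu_\varphi$.} Consider the loops $\ell$ in a fixed disk. The function $\psi_\ell$ vanishes identically unless $r(\ell)>-\epsilon$, and these loops have finite $W$-measure. All the $\psi_\ell$ vanish beyond a common value of $s$. By Lemma \ref{L:analytic}, they satisfy \eqref{E:gevrey} on $[\epsilon,\infty)$ with a common constant. Therefore
\[
\Delta(\ell)=\int_\epsilon^\infty\eta G\,\Lambda\psi_\ell\,ds
\]
is bounded on these loops, and for $s>\epsilon$ we may apply $\Lambda$ under both integrals in \eqref{E:key}. By \eqref{E:inverse} the right side becomes $\psi_D(s)$. Multiply by $\eta G$, integrate over $s>\epsilon$ and compare with \eqref{E:avoid}. We obtain
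\begin{equation}\label{E:agree}
\int_{\ell\subset D}\Delta\,dW=\nu_\varphi(H\subset D)\qquad\text{whenever }r(D)>2\epsilon.
\end{equation}

Let $T(H)$ be $H\cup e^{2\epsilon}\Ub$ with its holes filled. By \eqref{E:agree} and Lemma \ref{L:pi}, the measures $\Delta\,W$ and $\nu_\varphi$, restricted to any large disk, have the same image under $T$. Suppose $r(T(H))>2\epsilon$. Then the boundary of $\C\setminus T(H)$ lies in $H$. So $\C\setminus T(H)$ is open and closed in the connected set $\C\setminus H$, and $T(H)=H$. Hence $T^{-1}(A)=A$ for every $A\subset\{r>2\epsilon\}$. On $\{r>2\epsilon\}$ we also have $\Delta(\ell)=L(\psi_\ell)$. Thus
\begin{equation}\label{E:density}
\nu_\varphi=L(\psi_\ell)\,W(d\ell)\qquad\text{on }\{r>2\epsilon\}.
\end{equation}

{\em Step 3: positivity.} Fix an even $\varphi_1\ge0$ in $\G$ with integral $1$ and support in $[-1,1]$, and let $\varphi_n(y)=n\varphi_1(ny)$. For $\chi\in\G_+$ put
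\[
L_\ell(\chi)=L\big((\chi\circ h_\ell)\,h_\ell'/\eta\big).
\]
The density in \eqref{E:density} is nonnegative almost everywhere. So there is a loop $\ell$ such that $L_\ell(\varphi_n(r-\cdot))\ge0$ for all $n$ and almost all $r>2/n$. If $\chi\in\G_+$ is nonnegative and $n$ is large, then
\[
L_\ell(\chi*\varphi_n)=\int\chi(r)\,L_\ell(\varphi_n(r-\cdot))\,dr\ge0.
\]
The functions $\chi*\varphi_n$ satisfy \eqref{E:gevrey} with the constant of $\chi$, and they converge to $\chi$ with all derivatives. Dominated convergence gives $L_\ell(\chi)\ge0$. Since $h_\ell$ is an analytic diffeomorphism of $(0,\infty)$, every nonnegative $\psi\in\G_+$ arises from such a $\chi$. So $L$ is a positive functional on $\G_+$, and it is given by a Radon measure $\rho$ on $(0,\infty)$.

{\em Step 4: conclusion.} Let $\tilde\nu=\int\nu^s\rho(ds)$. By \eqref{E:smooth} and \eqref{E:density}, $\tilde\nu_{\varphi_n}=\nu_{\varphi_n}$ on $\{r>2/n\}$. Write a hull as $e^rH^\#$ with $r(H^\#)=0$. In these coordinates, averaging over dilations is convolution with $\varphi_n$ in the variable $r$. Both $\nu$ and $\tilde\nu$ are finite on sets where $H^\#$ stays bounded and $r$ stays in a compact subset of $(0,\infty)$. Letting $n\to\infty$ gives $\nu=\tilde\nu$ on $\{r>0\}$. Finally, Lemma \ref{L:nus} gives $k*\rho\le\eta G<\infty$, so $\rho$ is finite on bounded sets.
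\end{proof}

\section{Hulls whose boundary touches the circle}\label{S:T}

It remains to understand the hulls with $r(H)=0$. Theorem \ref{T:local} provides examples.

\begin{proposition}\label{P:nux}
For each $x\in[1,3]$ there is a one-sided probability measure $\nu_x$ with function $\theta_x/\eta$. It is carried by $\{r=0\}$.
\end{proposition}

\begin{proof}
The measure $\nu_1$ is the unit mass at $\Ub$. Let $1<x<3$, and consider the Brownian excursion measure in the exterior of $\Ub$. The excursions that leave a domain $D\supset\Ub$ have mass proportional to $1/\md(D\setminus\Ub)$, see \cite[Section 5.2]{L}. Take a Poisson sample of excursions, add $\Ub$ and fill the holes. Only finitely many excursions leave any given neighborhood of $\Ub$, so the result is a hull. For a suitable intensity its law is one-sided with function
\[
G(a)=e^{-\pi^2(x^2-1)/(12a)}.
\]
By \eqref{E:images}, $\eta G=\sum_j(-1)^jg_{x_j}$, where $x_j=\sqrt{(6j+1)^2+x^2-1}$. Here $x_0=x$, and $x_j\ge5$ for $j\ne0$. So \eqref{E:split} gives
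\[
\eta G=c_x\theta_x+k*\rho_0,\qquad\rho_0=\frac1{6\pi}\sum_j(-1)^j(g_{x_j-3}+g_{x_j+3}).
\]
By \eqref{E:read}, the measure $\rho$ of Theorem \ref{T:local} is $\rho_0(s)\,ds$. The part of the law on $\{r>0\}$ thus has the function $(k*\rho_0)/\eta$. The remaining part is then one-sided with function $c_x\theta_x/\eta$, and we divide it by $c_x$.

Since $\theta_x(a)/\eta(a)\to1$ uniformly as $a\to\infty$, the $\nu_x$ form a tight family of probability measures on continua. Lemma \ref{L:limit}, applied along a sequence $x\nearrow3$, gives $\nu_3$. By \eqref{E:read} its measure $\rho$ vanishes, so it is carried by $\{r=0\}$.
\end{proof}

To see that there is nothing else we use a theorem of Widder \cite{Wi}. It says that every nonnegative solution of \eqref{E:heat} in the quadrant $a,\tau>0$ has the form
\begin{equation}\label{E:widder}
v(a,\tau)=\int_{(0,\infty)}\big(g_{\tau-t}(a)-g_{\tau+t}(a)\big)\,\gamma(dt)+(p_\tau*\beta)(a),
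\end{equation}
with positive measures $\gamma$ on $(0,\infty)$ and $\beta$ on $[0,\infty)$.

\begin{theorem}\label{T:one}
A function $G$ is admissible if and only if
\begin{equation}\label{E:G}
\eta G=\int_{[1,3]}\theta_x\,\sigma(dx)+k*\rho
\end{equation}
for a finite measure $\sigma$ on $[1,3]$ and a measure $\rho$ on $(0,\infty)$ that is finite on bounded sets. The pair $(\sigma,\rho)$ is unique, and the one-sided measure is $\int\nu_x\,\sigma(dx)+\int\nu^s\rho(ds)$.
\end{theorem}

\begin{proof}
Lemma \ref{L:nus} and Proposition \ref{P:nux} show that this mixture has the function \eqref{E:G}. The mixture determines $\rho$, by \eqref{E:nus}. By \eqref{E:theta} it then determines the integrals of $\cos((2n+1)\pi x/6)/\cos(\pi x/6)$ against $\sigma$. These functions are polynomials of degree $n$ in $\cos^2(\pi x/6)$, so $\sigma$ is determined as well.

Now let $G$ be admissible and put $f=\eta G$. Since $g_{\tau-2}\ge g_{\tau+2}$, identity \eqref{E:split2} shows that $(p_\tau*\eta)/\eta$ is admissible. By Lemma \ref{L:conv} its measure $P_\tau$ has $P_\tau^\circ=p_\tau$. Composing with $P_\tau$, we see that $(p_\tau*f)/\eta$ is admissible. Theorem \ref{T:local} now gives positive measures $\rho_\tau$ with
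\[
\int\psi\,d\rho_\tau=\int(p_\tau*f)\,\Lambda\psi\,da,\qquad\psi\in\G_+,\ \tau>0.
\]
The right side is continuous in $\tau$. The function $(p_\tau*f)(a)$ solves \eqref{E:heat}, and $\Lambda$ commutes with differentiation. So the measure $\rho_\tau(da)\,d\tau$ satisfies \eqref{E:heat} when tested against products $\psi(a)\chi(\tau)$ with $\psi,\chi\in\G_+$. By density it satisfies \eqref{E:heat} as a distribution. The heat operator is hypoelliptic, so $\rho_\tau(da)=v(a,\tau)\,da$ for a smooth solution $v\ge0$. We represent $v$ as in \eqref{E:widder}.

For $\tau>3$ we can compute $v$ directly. Laplace transforms show that $p_\tau=k*(p_{\tau-3}+p_{\tau+3})/(6\pi)$. By \eqref{E:read},
\begin{equation}\label{E:v}
v(\cdot,\tau)=\frac1{6\pi}(p_{\tau-3}+p_{\tau+3})*f,\qquad k*v(\cdot,\tau)=p_\tau*f.
\end{equation}
Let $I$ be a bounded open interval in $(3,\infty)$. Since $f(0+)=0$, \eqref{E:v} shows that $\int_Iv(a,\tau)\,d\tau\to0$ as $a\searrow0$. On the other hand $\int_I(g_{\tau-t}-g_{\tau+t})(a)\,d\tau\to\sqrt{12}$ for $t\in I$. By Fatou's lemma $\gamma(I)=0$, so $\gamma$ is carried by $(0,3]$.

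For $0<t\le3<\tau$, another comparison of Laplace transforms gives
\[
k*(g_{\tau-t}-g_{\tau+t})=6\pi c_{3-t}\,p_\tau*\theta_{3-t}.
\]
Insert \eqref{E:widder} into the second identity in \eqref{E:v}, with $\tau=4$:
\[
p_4*f=p_4*\Big(6\pi\int_{(0,3]}c_{3-t}\theta_{3-t}\,\gamma(dt)+k*\beta\Big).
\]
The left side is finite, so the nonnegative function in parentheses is integrable on bounded sets, and we may cancel $p_4$. An atom of $\beta$ at $0$ contributes a multiple of $k=\theta_3$. Thus
\[
f=\int_{[0,3]}\theta_x\,\sigma(dx)+k*\rho
\]
almost everywhere, with $\sigma\ge0$ and with $\rho$ the restriction of $\beta$ to $(0,\infty)$. Since $\theta_x(a)$ is positive and continuous, $\sigma$ is finite and $\rho$ is finite on bounded sets. Both sides are then continuous, so the identity holds everywhere. Finally, $G$ is nondecreasing and hence bounded near $0$. By \eqref{E:small} and Fatou's lemma, $\sigma([0,1))=0$.
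\end{proof}

\begin{remark}
For $1<x<3$ we expect the boundary of a sample of $\nu_x$ to be one of the boundary-touching $\text{SLE}_{8/3}(\rho)$ bubbles of Zhan \cite{Z2}. We neither prove nor use this.
\end{remark}

\section{Thick loop measures}\label{S:L}

We obtain thick loops by attaching a hull to the outside of a Werner loop. For a one-sided measure $\nu$, let $\mu[\nu]$ be the image of $W\otimes\nu$ under
\[
(\ell,H)\mapsto K=\ell\cup\Phi_{\ell^+}(H\setminus\Ub).
\]
Put $\mu_x=\mu[\nu_x]$ and $\mu^s=\mu[\nu^s]$.

\begin{theorem}[Classification]\label{T:main}
The restriction families are exactly the measures
\begin{equation}\label{E:main}
\mu=\int_{[1,3]}\mu_x\,\sigma(dx)+\int_{(0,\infty)}\mu^s\,\rho(ds),
\end{equation}
where $\sigma$ is a finite measure and $\rho$ is a measure that is finite on bounded sets. The pair $(\sigma,\rho)$ is determined by $\mu$, and the mass function is given by
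\begin{equation}\label{E:F}
\eta F=\int_{[1,3]}k*\theta_x\,\sigma(dx)+k*k*\rho.
\end{equation}
For almost every $K$, both $\partial K^-$ and $\partial K^+$ are simple loops. Under $\mu_1=W$ they coincide. Under $\mu_x$, $1<x\le3$, they are distinct and they meet. Under $\mu^s$ they are disjoint and bound a ring domain of modulus $s$.
\end{theorem}

\begin{proof}
Let $\nu$ be one-sided with function $G$. Then
\[
\mu[\nu](K\subset D\setminus B)=\int_{\ell\subset D\setminus B}G(\md(D\setminus\ell^+))\,W(d\ell).
\]
This is finite, and by the conformal invariance of $W$ it is a function $F$ of $\md(D\setminus B)$. Taking $B=\Ub$ shows that $F$ is the function of $W_+\circ\nu$. Since $W_+^\circ=w*\eta=k$, Lemma \ref{L:conv} gives
\begin{equation}\label{E:FG}
\eta F=k*(\eta G).
\end{equation}
So $\mu[\nu]$ is a restriction family. It determines $\nu$, because $k$ can be cancelled. In view of Theorem \ref{T:one}, statements \eqref{E:main} and \eqref{E:F} and the uniqueness follow once we show that every mass function satisfies \eqref{E:FG} with an admissible $G$.

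Let $\mu$ satisfy \eqref{E:two}. For a hull $B$, let $M_B$ be the image under $K\mapsto K^+$ of the restriction of $\mu$ to $\{B\subset K^-\}$. The measure $M_{\Ub}$ is one-sided with function $F$, and it is carried by $\{r>0\}$. By Theorem \ref{T:local} and \eqref{E:nus}, there is a measure $m$ such that $\eta F=k*m$ and
\[
M_{\Ub}=\int\nu^s\,m(ds)=\iint\delta_{e^r\ell}\,m_\ell(dr)\,W^\#(d\ell).
\]
Here $m_\ell$ is the image of $(h_\ell'/\eta)\,m$ under $h_\ell$.

For $y>0$, dilation by $e^y$ carries $M_{\Ub}$ to $M_{e^y\Ub}$, which is at most $M_{\Ub}$. So for almost every $\ell$, each translate of $m_\ell$ by a positive rational is at most $m_\ell$. The distributional derivative of $m_\ell$ on $(0,\infty)$ is then nonnegative, and $m_\ell$ has a nondecreasing density. Therefore $m(ds)=\eta(s)G(s)\,ds$ with $G$ nondecreasing, and we take $G$ left-continuous. This proves \eqref{E:FG}. It remains to show that $G$ is admissible.

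By \eqref{E:disint},
\begin{equation}\label{E:MB}
M_B=1_{\{B\subset\ell^-\}}\,G(\md(\ell^-\setminus B))\,W(d\ell)
\end{equation}
when $B=\Ub$. Since $\Phi_B$ preserves both $\mu$ and $W$, \eqref{E:MB} holds for every hull $B$. Disintegrate the restriction of $\mu$ to $\{\Ub\subset K^-\}$ as $\int N_\ell\,W_+(d\ell)$, where $N_\ell$ is a finite measure on $\{K^+=\ell^+\}$. By \eqref{E:MB}, for almost every $\ell$ we have
\begin{equation}\label{E:cond}
N_\ell(B\subset K^-)=G(\md(\ell^-\setminus B))
\end{equation}
for all rational polygons $B$ with $\Ub\subset B\subset\ell^-$. Every hull in this range is a decreasing limit of such polygons, and $G$ is left-continuous. So \eqref{E:cond} holds for all these hulls.

Fix such an $\ell$. Let $\Psi$ map $\ell^-\setminus\Ub$ conformally onto $\{1<|z|<e^{s(\ell)}\}$, with $\ell$ corresponding to the unit circle. By \eqref{E:cond}, the image of $N_\ell$ under $K\mapsto\Ub\cup\Psi(K\setminus\ell)$ satisfies \eqref{E:one} for all $D$ with $\Ub\subset D\subset e^{s(\ell)}\U$. We can do this for a sequence of loops with $s(\ell)\to\infty$. The resulting measures are consistent by Lemma \ref{L:pi}, and their increasing limit is one-sided with function $G$. So $G$ is admissible.

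We turn to the geometric statements. The set $\partial K^-$ is a simple loop by the definition of $\mu[\nu]$, and $\partial K^+$ is one by \eqref{E:MB}. The map $\Phi_{\ell^+}$ extends to a homeomorphism of the closures. So the two loops meet if and only if $r(H)=0$, and they coincide if and only if $H=\Ub$. By \eqref{E:small}, $\nu_x(\{\Ub\})=\lim_{a\searrow0}\theta_x(a)/\eta(a)=0$ for $x>1$. The claims now follow from Proposition \ref{P:nux} and \eqref{E:nus}.
\end{proof}

\begin{corollary}\label{C:thin}
A restriction family carried by sets with empty interior is a multiple of Werner measure.
\end{corollary}

\begin{proof}
If $\partial K^-$ and $\partial K^+$ are distinct simple loops, then $K$ has interior points. So $\rho=0$ and $\sigma$ is carried by $\{1\}$.
\end{proof}

This contains the uniqueness theorem for conformal restriction families in \cite{B}. Both the simplicity of the loops and the linear growth of $F$ are now conclusions.

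\section{The mass of a ring domain}\label{S:M}

Let $F_x=(k*\theta_x)/\eta$ be the mass function of $\mu_x$, and put $q=e^{-2\pi^2/a}$. The functions $k$, $\theta_x$ and $\eta$ are all asymptotic to $e^{-a/12}$, so $F_x(a)\sim a$ as $a\to\infty$.

\begin{corollary}\label{C:mass}
For $1\le x<3$,
\begin{equation}\label{E:cardy}
F_x(a)=\frac{6\pi}{c_x}\prod_{n\ge1}(1-q^n)^{-1}\sum_{j\in\mathbb Z}(-1)^{j-1}j\,q^{((6j-3+x)^2-1)/24}.
\end{equation}
As $a\searrow0$ we have $F_x(a)\sim(6\pi/c_x)q^\alpha$ with $\alpha$ as in \eqref{E:alpha}, while $F_3(a)$ is asymptotic to a constant times $a^{-1}q^{35/24}$. Every mass function satisfies $F(a)=(6\pi\sigma(\{1\})+o(1))\,q^{5/8}$.
\end{corollary}

\begin{proof}
Use $\cosh^{-2}3u=4\sum_{j\ge1}(-1)^{j-1}je^{-6ju}$ in the Laplace transforms of $k*\theta_x$ and $k*k$. This gives
\[
c_x\,k*\theta_x=6\pi\sum_{j\in\mathbb Z}(-1)^{j-1}j\,g_{6j-3+x},\qquad k*k=36\pi^2\sum_{j\ge1}(-1)^{j-1}j\,p_{6j}.
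\]
By \eqref{E:images} and Euler's identity, $\eta=g_1\prod(1-q^n)$. Dividing gives \eqref{E:cardy} and the asymptotics. By \eqref{E:FG}, $F(a)/F_1(a)$ is an average of $G$ over $(0,a)$. It tends to $G(0+)=\nu(\{\Ub\})=\sigma(\{1\})$.
\end{proof}

For $x=1$, \eqref{E:cardy} is Cardy's formula \cite{C,ARS}. The case $x=2$, where $\alpha=1$, occurs for Brownian loops. Take the Brownian loop measure of \cite{LW2}, on oriented loops, and restrict it to the loops with winding number $1$ about $0$. Fill each loop to a thick loop $K$ in $\C\setminus\{0\}$. Call the loop {\em pinched} if $\partial K^-$ meets $\partial K^+$.

\begin{corollary}\label{C:brown}
The pinched Brownian loops of winding number $1$ induce the measure $\mu_2/(6\sqrt3\,\pi)$ on thick loops. Their mass in a ring domain of modulus $a$ is
\[
\prod_{n\ge1}(1-q^n)^{-1}\sum_{j\in\mathbb Z}(-1)^{j-1}j\,q^{j(3j-1)/2}.
\]
As $a\to\infty$, their share of the mass of all loops of winding number $1$ tends to $\pi/(3\sqrt3)$.
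\end{corollary}

\begin{proof}
The Brownian loop measure is conformally invariant and satisfies restriction \cite{LW2}. Computing on the flat cylinder of circumference $2\pi$ and height $a$, we find the mass function
\[
F(a)=\int_0^\infty\frac{dt}t\,\frac{2\pi\,e^{-2\pi^2/t}}{\sqrt{2\pi t}}\sum_{n\ge1}e^{-n^2\pi^2t/(2a^2)}=\sum_{n\ge1}q^n.
\]
Hence $\eta F=\sum_{n\ge1}\sum_{j\in\mathbb Z}(-1)^jg_{\xi(j,n)}$, where $\xi(j,n)=\sqrt{(6j+1)^2+24n}$. We have $\xi(0,1)=5$, and all other values are at least $7$. Applying \eqref{E:split} twice gives
\[
\eta F=k*\Big(\frac{c_2}{6\pi}\,\theta_2+k*\rho_0\Big)
\]
with $\rho_0$ integrable on bounded sets. By \eqref{E:FG} the function in parentheses is $\eta G$. By \eqref{E:read} and Theorem \ref{T:local}, $\rho=\rho_0(s)\,ds$. Hence $\sigma=\frac{c_2}{6\pi}\delta_2$, where $c_2=1/\sqrt3$. Theorem \ref{T:main} and \eqref{E:cardy} give the first two claims. The last follows from $F_2(a)\sim a$ and $F(a)\sim a/(2\pi^2)$.
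\end{proof}

\end{document}
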